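\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb,amsfonts}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bz}{\mathbf z}
\newcommand{\bt}{\mathbf t}
\newcommand{\bs}{\mathbf s}
\newcommand{\by}{\mathbf y}
\newcommand{\bg}{\mathbf g}
\newcommand{\rt}{\mathsf t}
\newcommand{\rs}{\mathsf s}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Img}{Im}

\begin{document}

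\title[Algebraic values of the elliptic gamma function]
{Elliptic hypergeometric sums and algebraic values of the elliptic gamma function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the values of the elliptic gamma function at torsion points
attached to a complex cubic field are algebraic, apart from an explicit
exponential factor. This settles the algebraicity part of a conjecture of
Bergeron, Charollois and Garc\'\i a. Together with their limit formula, it shows
that $\exp\zeta'(0)$ is algebraic for the partial zeta functions of any complex
cubic field, as predicted by Stark. The proof rests on a new finite summation
formula, which we derive from an elliptic partial fraction expansion.
\end{abstract}
\maketitle

\section{Introduction}

Since the work of Frenkel and Turaev \cite{ft}, a large part of the theory of
hypergeometric series has been lifted from rational and trigonometric functions
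to elliptic ones. This needs remarkably little input. Rosengren \cite{r}
obtained summation formulas on the root systems $A_n$ and $D_n$ from nothing more
than partial fraction expansions of theta functions. The role of Euler's gamma
function is played in this theory by Ruijsenaars's elliptic gamma function
\cite{ru}
\begin{equation}\label{eg}
\Ga(x;p,q)=\prod_{j,k=0}^\infty\frac{1-p^{j+1}q^{k+1}/x}{1-p^jq^kx},
\qquad |p|,\,|q|<1.
\end{equation}
A feature of the elliptic level that has attracted attention from the start is
modularity. For the function \eqref{eg}, the relevant group is
$\mathrm{SL}_3(\Z)$, as was found by Felder and Varchenko \cite{fv},
cf.~also \cite{fh}.

Modular functions are expected to have arithmetic special values. Torsion values
of the exponential function give the cyclotomic units, and torsion values of theta
functions give the elliptic units over imaginary quadratic fields. Hilbert's
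twelfth problem asks for functions that do the same for other number fields.
Stark's conjectures \cite{st,ta} predict the absolute values of the
corresponding units, in terms of derivatives of partial zeta functions. For
complex cubic fields, Bergeron, Charollois and Garc\'\i a \cite{bcg} conjectured
that the units themselves are given by the elliptic gamma function. They
supported this by numerical evidence and by proving a limit formula of Kronecker
type. (See \cite{rs} for an earlier conjecture on these fields, and \cite{mo} for
conjectures in higher degree.) As far as we know, it has remained open whether the
numbers in question are algebraic.

The purpose of this paper is to prove that they are. Our main result is
Theorem~\ref{main}. To give a concrete special case, let $n$ be a positive integer
and let $\ep$ be the root of
\begin{equation}\label{ex}
\ep^3-2\ep^2+(n+2)\ep-1=0
\end{equation}
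in the upper half-plane. Put $\tau=(\ep-1)/n$, $\tau'=\tau/\ep$,
$q=e^{2\pi i\tau}$ and $p=e^{2\pi i\tau'}$. Then
\begin{equation}\label{exv}
p^{1/24}q^{-1/24}\,\Ga(\zeta q;p,q)\quad\text{is algebraic whenever }\zeta^n=1.
\end{equation}
The general theorem applies to every complex cubic field and every conductor. It
implies that all the numbers constructed in \cite{bcg} are algebraic, and hence so
are the exponentials of the derivatives at $s=0$ of the partial zeta functions.
It should be stressed that the conjecture of \cite{bcg} says more, namely, that
these numbers are units in a specified ray class field and obey a reciprocity law.
We do not prove these further assertions.

For real quadratic fields, the analogous numbers are values of the double sine
function. Their algebraicity was recently proved by Radchenko and Wheeler
\cite{rw}, who found a finite pentagon identity for these values and showed that
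its solutions are rigid. We have borrowed from them the overall strategy of
combining a finite identity with a rigidity argument. In place of the pentagon
identity we use a matrix inversion, Theorem~\ref{inv}. It is a finite analogue of
the inversion formula of Spiridonov and Warnaar \cite{sw} for the root system
$C_1$. The summation runs over the fixed points of a unit, and this unit enters the
weights. The fact that the weights are \emph{irrational} is what forces rigidity.

Two further ideas are taken from elsewhere. The use of quasi-periodicity to
produce finite sums of residues occurs in the work of Garoufalidis and Kashaev
\cite{gk} and of Benini and Milan \cite{bm}. The use of logarithmic derivatives with
irrational coefficients goes back to Ax \cite{ax} and Rosenlicht \cite{ro}.

The paper is organized as follows. Section 2 explains, without any special
functions, how a matrix inversion can produce algebraic numbers. Section 3 contains
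notation and preliminaries on the elliptic gamma function. In Section 4 we turn a
partial fraction expansion into a residue identity, from which the matrix inversion
is derived in Section 5. The main theorem is proved in Section 6. Applications are
collected in Section 7, which is the only place where results from \cite{bcg} are
used.

\section{A lemma on matrix inversions}

Let $\xi\in\C$ be transcendental. Choose a transcendence basis for $\C$ containing
$\xi$, and let $F\subseteq\C$ be the algebraic closure of the field generated by the
other basis elements. Since $\C$ is algebraic over $F(\xi)$, it can be embedded over
$F(\xi)$ in the algebraically closed field of formal Puiseux series in $\xi$ with
coefficients in $F$. Let $\val x$ be the lowest exponent in the series for $x$. Then
$\val:\C^\times\to\Q$ is a homomorphism that vanishes on the algebraic numbers, and
$\val\xi=1$. By a \emph{valuation} we will always mean a map obtained in this way.
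Thus, a non-zero complex number is algebraic if and only if all its valuations vanish.

\begin{lemma}\label{rig}
Let $B$ be an invertible complex matrix with non-zero entries, such that the numbers
$P_{ij}=B_{ij}(B^{-1})_{ji}$ are algebraic. Suppose that, for some valuation,
$\val B_{ij}=\ell_{ij}+\alpha_i+\beta_j$ with all terms rational. Then
$$\sum_{i,j}P_{ij}\,\ell_{ij}\in\Q.$$
\end{lemma}

\begin{proof}
Let $D=\xi\,d/d\xi$, acting on Puiseux series. The constant term of $Dx/x$ is
$\val x$. By Jacobi's formula,
$$\frac{D\det B}{\det B}=\sum_{i,j}P_{ij}\,\frac{DB_{ij}}{B_{ij}}.$$
Since $P_{ij}\in F$, taking constant terms gives
$\val\det B=\sum P_{ij}\val B_{ij}$. All row and column sums of $P$ equal $1$, so
$\sum P_{ij}\ell_{ij}=\val\det B-\sum\alpha_i-\sum\beta_j$.
\end{proof}

As an illustration, for a $2\times2$ matrix we have $P_{11}=P_{22}$ and
$P_{12}=P_{21}=1-P_{11}$. If $P_{11}$ is irrational, the lemma shows that
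$B_{11}B_{22}/B_{12}B_{21}$ is algebraic. This is of course obvious, since the
quotient equals $P_{11}/(P_{11}-1)$. The point is that the argument still works for
large matrices, when we are unable to solve for the entries.

\section{Notation and preliminaries}

Throughout, $K\subseteq\C$ is a cubic field that is not contained in $\R$, and
$L\subseteq K$ is a free abelian group of rank three. We fix an element $\ep\neq1$ of
$K$ of norm $1$, such that $\ep L=L$. Its conjugates are $\ep$, $\bar\ep$ and
$\ep_0=|\ep|^{-2}\neq1$. We also fix a $\Q$-linear map $a:K\to\Q$ with $a(L)=\Z$, and
an element $\om\in L$ with $a(\om)=1$. We write
$$b(z)=a(\ep z),\qquad H=L\cap\ker a,\qquad e(z)=e^{2\pi iz}.$$

Since $K\cap\R=\Q$, the group $H$ is a lattice in $\C$. The forms $a$ and $b$ are
linearly independent, so $H\cap\ep^{-1}H=\Z\ga$ for some $\ga\neq0$. We choose the sign
of $\ga$ so that
\begin{equation}\label{im}
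\Img(z/\ga)=c\,\big(\ep_0\,a(z)-b(z)\big),\qquad z\in K,
\end{equation}
with a constant $c>0$. This is possible because, as non-zero real linear forms on
$K\otimes\R$, both $\Img(z/\ga)$ and $\ep_0a(z)-b(z)$ vanish on the plane spanned by
$\ga$ and the kernel of $K\otimes\R\to\C$. Finally, we write
$$H=\ga(\Z+\Z\tau),\qquad\ep^{-1}H=\ga(\Z+\Z\tau'),\qquad q=e(\tau),\qquad p=e(\tau'),$$
with $\tau$ and $\tau'$ in the upper half-plane.

The elliptic gamma function attached to these data is \cite{fh}
\begin{equation}\label{gl}
\Ga_L(z)=\frac{\prod_{a(\la)>0\geq b(\la)}\big(1-e((\la-z)/\ga)\big)}
{\prod_{a(\la)\leq0<b(\la)}\big(1-e((z-\la)/\ga)\big)},
\end{equation}
where $\la$ runs over $L/\Z\ga$. The products converge by \eqref{im}. If
$L=H+\ep^{-1}H$, then $\Ga_L(z)=\Ga(q\,e(z/\ga);p,q)$. In general, $\Ga_L$ is a finite
product of such functions. It has period $\ga$, and it is finite and non-zero on the
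line $\R\ga$. At $z=0$, all factors with $a(\la)b(\la)\neq0$ cancel, and
\begin{equation}\label{g0}
\Ga_L(0)=\prod_{k=1}^\infty\frac{1-p^k}{1-q^k}
=e\left(\frac{\tau-\tau'}{24}\right)\frac{\eta(\tau')}{\eta(\tau)}.
\end{equation}
The quotient of Dedekind eta functions is algebraic. Indeed, the modular discriminant
of a lattice is homogeneous of degree $-12$, so the $24$th power of this quotient is
$\ep^{12}$.

We take as our theta function the Weierstrass function $\si(z)$ of the lattice $H$.
It is odd, $\si'(0)=1$, and
\begin{equation}\label{qp}
\si(z+h)=e^{Q(z,h)}\si(z),\qquad h\in H,
\end{equation}
where $Q$ is a polynomial of degree two in $z$ and the integer coordinates of $h$, and
is affine in $z$. The elliptic Pochhammer symbols are
$$(z)_k=\si(z)\si(z+\om)\dotsm\si(z+(k-1)\om),\qquad (z)_{-k}=1/(z-k\om)_k,
\qquad k\geq0.$$
Let $\chi(z)=1$ if $z\in L$ and $a(z)\leq0$, and $\chi(z)=0$ otherwise. Then the order
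of $(z)_k$ at the point $z$ is $\chi(z)-\chi(z+k\om)$, and the order of $\Ga_L$ is
$\chi(\ep z)-\chi(z)$.

We will work on the group
$$\cZ=\{\bz=(z,z')\in\C^2;\ z'-\ep z\in L\},$$
which contains $L\times L$. We view it as a disjoint union of complex lines, each with
coordinate $z$. A \emph{polynomial} on $\cZ$ is a polynomial in $z$ and the integer
coordinates of $z'-\ep z$. We write $f\approx g$ if $f/g=e^Q$ for a polynomial $Q$ of
degree at most two. The basic function on $\cZ$ is
$$\Phi(z,z')=\frac{\Ga_L(z)}{(\ep z)_k},\qquad k=a(z'-\ep z).$$
Its order at $(z,z')$ is $\chi(z')-\chi(z)$.

\begin{lemma}\label{phi}
For each $\bg=(\la,\mu)\in L\times L$ there is a polynomial $Q_\bg$ of degree at most
two, such that
\begin{equation}\label{sh}
\Phi(\bz+\bg)=e^{Q_\bg(\bz)}\,\frac{(z)_{a(\la)}}{(z')_{a(\mu)}}\,\Phi(\bz).
\end{equation}
Moreover,
\begin{equation}\label{re}
\Phi(\bz)\,\Phi(-\bz)\approx\si(z')/\si(z).
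\end{equation}
\end{lemma}

\begin{proof}
We first note that
\begin{equation}\label{gs}
\frac{\Ga_L(z+\la)}{\Ga_L(z)}\approx\frac{(z)_{a(\la)}}{(\ep z)_{b(\la)}},\qquad
\Ga_L(z)\Ga_L(-z)\approx\frac{\si(\ep z)}{\si(z)}.
\end{equation}
In each case, the two sides have the same divisor. On the left-hand sides, the factors
from \eqref{gl} cancel except along finitely many half-lines in $L/\Z\ga$. Each
half-line contributes an entire function of order two, or its reciprocal. Thus,
\eqref{gs} follows from Hadamard's factorization theorem.

Let $k=a(z'-\ep z)$. The difference $z'-\ep z-k\om$ lies in $H$ and is linear in $\bz$.
By \eqref{qp}, it follows that for fixed $\mu$
$$\frac{\Phi(z,z'+\mu)}{\Phi(z,z')}=\frac1{(\ep z+k\om)_{a(\mu)}}
\approx\frac1{(z')_{a(\mu)}}.$$
Next, $\ep\la-b(\la)\om$ is a fixed element of $H$. Applying \eqref{qp} to each factor
and summing the exponents, which gives a quadratic polynomial in $z$ and $k$, we find
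that
$$(\ep z+\ep\la)_{k-b(\la)}\approx(\ep z+b(\la)\om)_{k-b(\la)}
=\frac{(\ep z)_k}{(\ep z)_{b(\la)}}.$$
Together with \eqref{gs}, this shows that
$\Phi(z+\la,z')\approx(z)_{a(\la)}\Phi(z,z')$, and \eqref{sh} follows. Finally,
\eqref{re} follows from \eqref{gs} and
$(x)_k(-x)_{-k}=(-1)^k\si(x)/\si(x+k\om)$.
\end{proof}

We also need regularized values at the zeroes and poles. Let $(z)_k^*$ be the leading
coefficient in the Laurent expansion of $(z+\de)_k$ in $\de$, and define the non-zero
number $\Phi^*(z,z')$ by
\begin{equation}\label{star}
\Phi(z+\de,z'+\ep\de)\sim\Phi^*(z,z')\,\de^{-\chi(z)}(\ep\de)^{\chi(z')},
\qquad\de\to0.
\end{equation}
Then \eqref{sh} remains valid if $\Phi$ and the Pochhammer symbols are replaced by their
starred versions.

The unit $\ep$ acts on $K/L$, and we will sum over the finite groups
$$G_\pm=\{y\in K/L;\ \ep y=\pm y\}.$$
Their intersection consists of the elements of $G_+$ with $2y=0$. If $\ep_0<1$, then
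$|G_\pm|=(1\mp\ep)(1\mp\bar\ep)(1\mp\ep_0)$. Since $\bar\ep\ep_0=1/\ep$, it follows that
\begin{equation}\label{count}
\frac12\left(\frac{|G_+|}{1-\ep}+\frac{|G_-|}{1+\ep}\right)=1+\frac1\ep.
\end{equation}

\section{Elliptic partial fraction expansions}

We need one classical identity for theta functions,
\begin{equation}\label{ww}
\sum_{k=1}^n\frac{\prod_{j=1}^n\si(u_k+x_j)}{\prod_{j\neq k}\si(u_k-u_j)}=0,\qquad
\sum_{j=1}^n(u_j+x_j)=0.
\end{equation}
It can be found in \cite[p.~451]{ww}, and it is the identity on which the $A_n$
summations in \cite{r} are built. Take $n=4$ and
$(u_1,u_2,u_3,u_4)=(z,-z,z',-z'-\om)$. If $x_1+\dots+x_4=\om$ and
$A(z)=\prod_{j=1}^4\si(x_j+z)$, we obtain
\begin{equation}\label{pf}\begin{split}
&\frac{A(z)}{\si(2z)\si(z-z')\si(z+z'+\om)}
-\frac{A(-z)}{\si(2z)\si(z+z')\si(z-z'-\om)}\\
&\quad=\frac{A(z')}{\si(2z'+\om)\si(z+z')\si(z-z')}
-\frac{A(-z'-\om)}{\si(2z'+\om)\si(z+z'+\om)\si(z-z'-\om)}.
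\end{split}\end{equation}

In the rest of this section, $x_1,\dots,x_4$ are elements of $K$ with sum $\om$,
such that
\begin{enumerate}
\item[(a)] multiplication by $\ep$ permutes their classes in $K/L$,
\item[(b)] $x_i+x_j\notin L$ for $i\neq j$,
\item[(c)] $a(x_j)<0$ whenever $2x_j\in L$.
\end{enumerate}
We say that $z\in K$ is \emph{good} if $2z\notin H$ and, for each $j$ and each choice of
sign, $x_j\pm z\in L$ implies $a(x_j\pm z)\leq0$.

Every class in $K/L$ has a good representative. If $x_j\pm z\in L$ occurs for at most
one of the two signs, it is enough to take $a(z)$ large and of the opposite sign. If it
occurs for both signs, then by (b) only one index $j$ is involved, and $2x_j\in L$. In
that case $z=x_j$ is good, by (c).

\begin{proposition}\label{res}
Assume that $\ep_0<1$. Let $U$ be a meromorphic function on $\cZ$, such that
$U(z,z')\si(z)^2/\si(z')^2$ is invariant under $H\times H$, such that
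\begin{equation}\label{us}
\frac{U(z+\om,z')}{U(z,z')}=\frac{A(z)}{A(-z-\om)},\qquad
\frac{U(z,z'+\om)}{U(z,z')}=\frac{A(-z'-\om)}{A(z')},
\end{equation}
and such that the order of $U$ at $(z,z')$ is
\begin{equation}\label{uo}
\sum_{j=1}^4\big(\chi(x_j+z')+\chi(x_j-z')-\chi(x_j+z)-\chi(x_j-z)\big).
\end{equation}
Choose a good representative $z_y$ for each $y\in K/L$. Then
\begin{equation}\label{ri}
\frac1{1-\ep}\sum_{y\in G_+}U(z_y,z_y)+\frac1{1+\ep}\sum_{y\in G_-}U(-z_y,z_y)=0.
\end{equation}
\end{proposition}

\begin{proof}
Consider the differentials
$$W_1=U\,\frac{\si(2z)\,dz}{\si(z+z')\si(z-z')},\qquad
W_2=-U\,\frac{A(-z)}{A(z')}\,\frac{\si(2z'+\om)\,dz}{\si(z+z')\si(z-z'-\om)}.$$
The first one is invariant under $H\times H$, by assumption. So is the second one, since
$W_2/W_1$ is elliptic in each variable, in view of $\sum x_j=\om$. Thus, both are defined
on $Z=\cZ/(H\times H)$. Let $T_1$ and $T_2$ be the translations by $(\om,0)$ and
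$(0,\om)$. Multiplying \eqref{pf} by $U\si(2z)\si(2z'+\om)\,dz/A(z')$ and using
\eqref{us} gives
\begin{equation}\label{cl}
T_1^*W_2-W_2=T_2^*W_1-W_1.
\end{equation}

The components of $Z$ are indexed by the finite group $L/(H+\ep H)$, and each of them is
a cylinder $\C/\Z\ga$. We define the \emph{height} of a point as
$c^{-1}\Img(z/\ga)-a(z'-\ep z)$. By \eqref{im}, this is a function on $Z$, which is
increased by $\ep_0$ under $T_1$ and decreased by $1$ under $T_2$. Each level set consists
of one circle around each cylinder. Integrating \eqref{cl} over a generic level set, at
height $\varkappa$ say, we find that
\begin{equation}\label{rs}
\sum_{\varkappa-1<\text{height}<\varkappa}\Res W_1
+\sum_{\varkappa<\text{height}<\varkappa+\ep_0}\Res W_2=0.
\end{equation}
Both sums are finite.

All poles of $W_1$ and $W_2$ have $z,z'\in K$. We split \eqref{rs} according to the
orbits of the group generated by $T_1$ and $T_2$. An orbit is determined by the class $y$
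of $z'$ in $K/L$. It is a square grid, with coordinates $m=a(z)$ and $n=a(z')$, on which
the height is $\ep_0m-n$. To the edge from a point $\bz$ to $T_i\bz$ we assign the weight
$\Res_\bz W_i$. By \eqref{cl}, the total weight of a path with steps $T_1$ and $T_2$
depends only on its end points.

The strip $\varkappa-1<\ep_0m-n<\varkappa+\ep_0$ contains exactly one point of the orbit
for each value of $m+n$. These points form an infinite path, which takes a step $T_1$ when
the height is below $\varkappa$ and a step $T_2$ when it is above. The contribution of the
orbit to \eqref{rs} is the total weight of this path. We may truncate it at two distant
points $(m_-,n_-)$ and $(m_+,n_+)$, where $\pm m_\pm$ are large and
$n_\pm=\ep_0m_\pm+O(1)$. With $n_0=a(z_y)$, we then replace it by the path
$$(m_-,n_-)\longrightarrow(m_-,n_0)\longrightarrow(m_+,n_0)\longrightarrow(m_+,n_+),$$
which consists of three straight segments.

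Let $k_\pm$ be the number of indices $j$ such that $x_j\pm z\in L$. It is constant on the
orbit and, by (a), it is unchanged if $z$ is replaced by $z'$.

We claim that the two vertical segments have weight zero. Since $\ep_0<1$, they stay far
from the lines $m=\pm n$, so the factors $\si(z+z')$ and $\si(z-z'-\om)$ do not vanish
there. By \eqref{uo}, the order of $UA(-z)/A(z')$ is
$$\sum_{j=1}^4\big(\chi(x_j+z'+\om)+\chi(x_j-z')\big)
-\sum_{j=1}^4\big(\chi(x_j+z)+\chi(x_j-z+\om)\big).$$
On the first segment, the second sum equals $k_+$. The first sum is at least $k_+$, since
$n+1\leq n_0$ and $z_y$ is good. On the last segment, the second sum equals $k_-$, and the
first sum is at least $k_-$ since $n\geq n_0$. In both cases $W_2$ is regular.

On the horizontal segment we have $z'=z_y$. The terms in \eqref{uo} involving $z'$ then add
up to their maximal value $k_++k_-$, so $U$ is regular. Hence, the only possible poles of
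$W_1$ are at $(z_y,z_y)$, which is in the orbit if and only if $y\in G_+$, and at
$(-z_y,z_y)$, which is in the orbit if and only if $y\in G_-$. These are distinct points of
$Z$, since $2z_y\notin H$. As $dz'=\ep\,dz$, the residues are $U(z_y,z_y)/(1-\ep)$ and
$U(-z_y,z_y)/(1+\ep)$. Summing over all orbits gives \eqref{ri}.
\end{proof}

\section{A finite elliptic matrix inversion}

In this section we assume that $\ep_0<1$, and we fix $v\in G_+$ with $2v\neq0$. We will
construct a matrix $M$ from values of $\Phi^*$. Its columns are indexed by
$$Y=(G_+\cup G_-)/\{\pm1\}.$$
Its rows are indexed by the set $X$ of unordered pairs $\rt=\{t_1,t_2\}$ of elements of
$K/L$, not necessarily distinct, such that $t_1+t_2=v$ and $\{\ep t_1,\ep t_2\}=\rt$. Thus,
$\rt=\{t,v-t\}$, where $t$ belongs to one of the sets
$$C_+=G_+,\qquad C_-=\{t\in K/L;\ (1+\ep)t=v\}.$$
Note that $C_-$ is a coset of $G_-$, and that $C_+\cap C_-$ consists of the elements of
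$G_+$ with $2t=v$.

We introduce the weights
$$w_+=\frac1{1-\ep},\qquad w_-=\frac1{1+\ep},\qquad
w_0=\frac{w_++w_-}2=\frac1{1-\ep^2}.$$
For $y\in Y$, let $w(y)=w_0$ if $2y=0$, and otherwise $w(y)=w_\pm$ for $y\in G_\pm$.
Similarly, let $w(\rt)=w_0$ if $t_1=t_2$, and otherwise $w(\rt)=w_\pm$ for
$t_1\in C_\pm$. Then, for any function $g$,
\begin{equation}\label{wt}\begin{split}
\sum_{y\in Y}w(y)g(y)&=\frac12\sum_\pm w_\pm\sum_{y\in G_\pm}g(y),\\
\sum_{\rt\in X}w(\rt)g(\rt)&=\frac12\sum_\pm w_\pm\sum_{t\in C_\pm}g(\{t,v-t\}).
\end{split}\end{equation}
The same count with all weights replaced by $1$ shows that $|X|=|Y|=(|G_+|+|G_-|)/2$.

Let $\nu(\rt,y)$ be the number of zeroes among the four classes $t_j\pm y$. Suppose that it
is positive, say $t_j=\pm y$. If $y\in G_-$, then $-t_j=\ep t_j$ belongs to $\rt$. Since
$t_1\neq-t_2$, this forces $2t_j=0$. Hence $t_j\in G_+$ in any case. It follows that the
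pairs with $\nu>0$ are
\begin{equation}\label{sp}
(\rt,y)=(\{t,v-t\},\pm t),\qquad t\in G_+,
\end{equation}
and that each of them is obtained from exactly one $t$. We have $\nu=2$ if $2t=0$ or $2t=v$,
and $\nu=1$ otherwise. In particular, $\nu$ is even when $y\in G_-$. Since
$w_+(\ep-1)=w_0(\ep^2-1)=-1$, all the pairs \eqref{sp} satisfy
\begin{equation}\label{sw}
w(\rt)\,w(y)\,\big(\ep^{\nu(\rt,y)}-1\big)=-w_+.
\end{equation}

To define $M$, we choose representatives in $K$, denoted by the same letters as their
classes. We do this so that $t_1+t_2$ is the same element of $K$ for all $\rt\in X$. Put
$\bt_j=(t_j,t_j)$ if the class of $t_1$ is in $C_+$, and otherwise $\bt_1=(t_1,t_2)$,
$\bt_2=(t_2,t_1)$. Similarly, put $\by=(y,y)$ if the class of $y$ is in $G_+$, and otherwise
$\by=(y,-y)$. These points all lie in $\cZ$, and $\bt_1+\bt_2$ is independent of $\rt$. Let
$$M(\rt,y)=\prod_{j=1}^2\Phi^*(\bt_j+\by)\,\Phi^*(\bt_j-\by).$$

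\begin{theorem}\label{inv}
For $\rs,\rt\in X$, the following identity holds:
\begin{equation}\label{ie}
\ep\,w(\rt)\sum_{y\in Y}w(y)\,\ep^{\nu(\rt,y)}\,\frac{M(\rt,y)}{M(\rs,y)}=\de_{\rs\rt}.
\end{equation}
\end{theorem}

\begin{proof}
Suppose first that $\rs=\rt$. By \eqref{count}, \eqref{wt} and \eqref{sw}, the left-hand
side is $(1+\ep)w(\rt)-\ep w_+d$, where $d$ is the number of distinct elements of $\rt$ that
lie in $G_+$. The cases $d=0,1,2$ correspond to $w(\rt)=w_-,w_0,w_+$. In each of them the
result is $1$.

Now let $\rs\neq\rt$. We consider the even meromorphic function
$$R(\bz)=\prod_{j=1}^2\frac{\Phi(\bt_j+\bz)\,\Phi(\bt_j-\bz)}{\Phi(\bs_j+\bz)\,\Phi(\bs_j-\bz)}$$
on $\cZ$. When $\bz$ is shifted by $\bg=(\la,\mu)$, the exponentials in \eqref{sh} contribute
to the numerator the terms $Q_\bg(\bt_j+\bz)-Q_\bg(\bt_j-\bz-\bg)$, which are affine in
$\bt_j$. Since $\bt_1+\bt_2=\bs_1+\bs_2$, they cancel against those from the denominator.
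Thus,
\begin{equation}\label{rsh}\begin{split}
R(z+\la,z'+\mu)&=\frac{\rho_\la(z)}{\rho_\mu(z')}\,R(z,z'),\\
\rho_\la(z)&=\prod_{j=1}^2
\frac{(t_j+z)_{a(\la)}\,(s_j-z-\la)_{a(\la)}}{(t_j-z-\la)_{a(\la)}\,(s_j+z)_{a(\la)}}.
\end{split}\end{equation}
In particular, $R$ is invariant under $H\times H$.

Define $R^*$ and $\rho_\la^*$ by putting a star on each factor. They also satisfy
\eqref{rsh}. It is clear that $\rho^*_\la(-z-\la)=1/\rho^*_\la(z)$, and that
$\rho_{-2z}^*(z)=1$ when $2z\in L$. Hence, $R^*(z,z)$ and $R^*(-z,z)$ are unchanged under
$z\mapsto z+\la$, and they are equal when $2z\in L$. It follows that, for any representative
$z$ of a class $y\in G_\pm$,
\begin{equation}\label{rm}
R^*(\pm z,z)=M(\rt,y)/M(\rs,y).
\end{equation}

We will apply Proposition \ref{res} with
$$x_j=t_j+k_j\om,\qquad x_{j+2}=\om-s_j-l_j\om,\qquad j=1,2,$$
where the integers $k_j$, $l_j$ satisfy $k_1+k_2-l_1-l_2=-1$. Then $\sum x_j=\om$, and (a) is
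clear. Condition (b) holds because $v\neq0$ and because distinct elements of $X$ are disjoint.
Since $2v\neq0$, not all the $2x_j$ lie in $L$, so the integers can be chosen so that (c)
holds. Let
$$U(z,z')=R(z,z')\,\frac{f(z)}{f(z')},\qquad
f(z)=\prod_{j=1}^2\frac{(t_j+z)_{k_j}(t_j-z)_{k_j}}{(s_j+z)_{l_j}(s_j-z)_{l_j}}.$$
The function $f(z)\si(z)^2$ is elliptic, so $U$ has the required invariance under $H\times H$.
Moreover, $\rho_\om(z)f(z+\om)/f(z)=A(z)/A(-z-\om)$, which gives \eqref{us}.

By \eqref{star}, we have as $\de\to0$ that
\begin{equation}\label{ua}
U(z+\de,z'+\ep\de)\sim R^*(z,z')\,\frac{f^*(z)}{f^*(z')}\,
\frac{\de^{u(z)}(-\de)^{u(-z)}}{(\ep\de)^{u(z')}(-\ep\de)^{u(-z')}},
\end{equation}
where the even function $f^*$ is obtained by putting a star on each factor of $f$, and
$$u(z)=\sum_{j=1}^2\big(\chi(\om-x_{j+2}+z)-\chi(x_j+z)\big).$$
Note that $\chi(\om-x)+\chi(x)$ is the characteristic function of $L$. The number of classes
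$s_j\pm z$ that vanish in $K/L$ is the same for $z$ and for $z'$. Therefore, \eqref{ua} shows
that the order of $U$ is given by \eqref{uo}.

If $z$ is a good representative of $y\in G_\pm$, the terms $\chi(\om-x_{j+2}\pm z)$ all
vanish, and $u(z)+u(-z)=-\nu(\rt,y)$. By \eqref{rm} and \eqref{ua},
$$U(\pm z,z)=(\pm\ep)^{\nu(\rt,y)}\,\frac{M(\rt,y)}{M(\rs,y)}.$$
The sign may be omitted, since $\nu$ is even for $y\in G_-$. In view of \eqref{wt}, the
identity \eqref{ri} now states that the sum in \eqref{ie} vanishes.
\end{proof}

\section{Algebraicity of special values}

The special values that we are interested in are the numbers $\Phi^*(z,z)$, where $z$ belongs
to the lattice
$$L_+=\{z\in K;\ (\ep-1)z\in L\}.$$

\begin{theorem}\label{pol}
Assume that $\ep_0<1$. For any valuation, the function $z\mapsto\val\Phi^*(z,z)$ on $L_+$ is a
polynomial of degree at most three. Consequently, if $z_i\in L_+$ and $n_i\in\Z$ are such that
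$\sum_in_i\,g(z_i)=0$ for all polynomials $g$ of degree at most three on $K\simeq\Q^3$, then
$\prod_i\Phi^*(z_i,z_i)^{n_i}$ is algebraic.
\end{theorem}

\begin{proof}
Write $\tilde\bz=(z',z)$, and let $\Lambda=\{\bz\in\cZ;\ \tilde\bz\in\cZ\}$. This is a free
abelian group of rank six, which contains $L\times L$ as a subgroup of finite index. The first
coordinate identifies $\Lambda/(L\times L)$ with $G=\{y\in K/L;\ \ep^2y=y\}$. Consider the
function
$$\phi(\bz)=\tfrac12\val\big(\Phi^*(\bz)\,\Phi^*(\tilde\bz)\big),\qquad\bz\in\Lambda.$$

If $Q$ is a polynomial on $\Lambda$ with complex coefficients, then $\val e^Q$ is a polynomial
with rational coefficients, of no higher degree. When \eqref{sh} is applied to
$\Phi^*(\bz)\Phi^*(\tilde\bz)$, the Pochhammer symbols cancel. Hence, for each
$\bg\in L\times L$, the difference $\phi(\bz+\bg)-\phi(\bz)$ is a polynomial on $\Lambda$ of
degree at most two. It follows that $\phi$ agrees on each coset of $L\times L$ with a polynomial
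of degree at most three. These polynomials have the same differences, so they differ by
constants. That is,
$$\phi(\bz)=\psi(z)+\pi(\bz),$$
where $\psi:G\to\Q$, and $\pi$ is a rational polynomial of degree at most three.

In the same way, \eqref{re} shows that $\phi(\bz)+\phi(-\bz)$ is a polynomial. Then
$\psi(z)+\psi(-z)$ is a periodic polynomial, and thus a constant. After moving a constant from
$\psi$ to $\pi$, we may assume that $\psi$ is odd.

Since $\phi(z,z)=\val\Phi^*(z,z)$, it is enough to prove that $\psi(v)=0$ for $v\in G_+$. This
is clear if $2v=0$. Otherwise, we apply Theorem \ref{inv}. It shows that the square matrix
$B(\rt,y)=1/M(\rt,y)$ is invertible, and that the numbers in Lemma \ref{rig} are
$$P(\rt,y)=\ep\,w(\rt)\,w(y)\,\ep^{\nu(\rt,y)}\in K.$$
The four points $\bt_j\pm\by$ are permuted by $\bz\mapsto\tilde\bz$, so
$$\val M(\rt,y)=\sum_{j,\pm}\phi(\bt_j\pm\by)=\ell(\rt,y)+\sum_{j,\pm}\pi(\bt_j\pm\by),\qquad
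\ell(\rt,y)=\sum_{j,\pm}\psi(t_j\pm y).$$
By Taylor's formula, $\pi(\bt+\by)+\pi(\bt-\by)-2\pi(\bt)$ is affine in $\bt$. As $\bt_1+\bt_2$
is fixed, the terms involving $\pi$ add up to a function of $\rt$ plus a function of $y$. Lemma
\ref{rig} then gives
\begin{equation}\label{rat}
S=\sum_{\rt\in X,\,y\in Y}P(\rt,y)\,\ell(\rt,y)\in\Q.
\end{equation}

We compute $S$ by writing $\ep^\nu=1+(\ep^\nu-1)$. By \eqref{wt}, the first term contributes
$$S_1=\ep\sum_{\alpha,\beta\in\{+,-\}}w_\alpha w_\beta\sum_{t\in C_\alpha}\sum_{y\in G_\beta}\psi(t+y).$$
Since $\psi$ is odd, the inner double sum vanishes unless $\alpha=\beta=-$. For $\alpha=+$ this
is seen from the involution $(t,y)\mapsto(-t,-y)$, and for $(\alpha,\beta)=(-,+)$ from
$(t,y)\mapsto(v-t,-v-y)$. Hence, $S_1$ is a rational multiple of $\ep/(1+\ep)^2$.

By \eqref{sp} and \eqref{sw}, the second term contributes
$$S_2=-\ep w_+\sum_{t\in G_+}\big(\psi(0)+\psi(2t)+\psi(v)+\psi(v-2t)\big)
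=\frac{\ep}{\ep-1}\,|G_+|\,\psi(v),$$
where we used the involutions $t\mapsto-t$ and $t\mapsto v-t$.

If $\psi(v)\neq0$, it now follows from \eqref{rat} that
$$\frac\ep{\ep-1}=r_1+r_2\,\frac\ep{(1+\ep)^2}$$
for some $r_1,r_2\in\Q$. Then $\ep$ is a root of
$$x(x+1)^2-r_1(x-1)(x+1)^2-r_2\,x(x-1),$$
so this polynomial equals $1-r_1$ times the minimal polynomial of $\ep$. The latter has constant
term $-1$, since $\ep$ has norm $1$. Comparing constant terms gives $r_1=r_1-1$, which is absurd.
Thus $\psi(v)=0$.
\end{proof}

On the line $\Q\ga$, the polynomial in Theorem \ref{pol} can be determined. This leads to our main
result, in which there is no restriction on $\ep_0$.

\begin{theorem}\label{main}
If $z\in\Q\ga$ and $(\ep-1)z\in L$, then
$$e\left(\frac{\tau'-\tau}{24}\right)\Ga_L(z)$$
is a non-zero algebraic number.
\end{theorem}

\begin{proof}
Replacing $(\ep,a)$ by $(\ep^{-1},b)$ changes the sign of $\ga$, interchanges $\tau$ and $\tau'$
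and replaces $\Ga_L$ by $1/\Ga_L$. We may therefore assume that $\ep_0<1$.

Since $a(z)=b(z)=0$, we have $\Phi(jz,jz)=\Ga_L(jz)$ for $j\in\Z$. By \eqref{star}, this agrees with
$\Phi^*(jz,jz)$ up to a possible factor $\ep$. Theorem \ref{pol} shows that, for any valuation,
$\val\Ga_L(jz)$ is a polynomial in $j$. It is also periodic, since $\Ga_L$ has period $\ga$, and hence
it is constant. Thus, all valuations of $\Ga_L(z)/\Ga_L(0)$ vanish, so this number is algebraic. The
result now follows from \eqref{g0}.
\end{proof}

\section{Applications}

We first verify the example from the introduction. The polynomial in \eqref{ex} is increasing on $\R$
and does not vanish at $\pm1$, so it defines a complex cubic field. We have
$$\ep=1+n\tau,\qquad\ep\tau=\tau-\tau'-1,\qquad\ep\tau'=\tau.$$
We may thus take $L=\Z+\Z\tau+\Z\tau'$, and let $a$ be the coefficient of $\tau'$. Then $\ga=1$,
$\Ga_L(z)=\Ga(q\,e(z);p,q)$ and $1/n\in L_+$. Hence, \eqref{exv} is a special case of Theorem
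\ref{main}. Our proof does not identify the algebraic numbers. For $n=3$ and $\zeta=e(1/3)$, a numerical
evaluation suggests that $x=\Ga(\zeta q;p,q)/\Ga(\zeta^2q;p,q)$ satisfies $x^3+x^{-3}=3\ep-\ep^2$.

The exponential factor in Theorem \ref{main} can be removed by comparing two lattices.

\begin{corollary}\label{sm}
Let $N$ be a positive integer such that $L'=L+\Z\ga/N$ is stable under $\ep$. If $z\in\Q\ga$ and
$(\ep-1)z\in L$, then $\Ga_{L'}(z)/\Ga_L(z)^N$ is algebraic.
\end{corollary}

\begin{proof}
Passing from $L$ to $L'$, with the same $a$ and $\ep$, replaces $(\ga,\tau,\tau')$ by
$(\ga/N,N\tau,N\tau')$. It remains to apply Theorem \ref{main} to both lattices.
\end{proof}

We now recall the construction of Bergeron, Charollois and Garc\'\i a \cite{bcg}. Let
$\mathfrak f\neq\mathcal O_K$ be an ideal such that the narrow ray class field modulo $\mathfrak f$ is
totally complex. Let $\mathfrak a$ be an ideal of prime norm $N$, coprime to $6\mathfrak f$, and let
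$\mathfrak b$ be an integral ideal coprime to $\mathfrak{af}$. Put $L=\mathfrak f\mathfrak b^{-1}$, and let
$\ep$ generate the group of totally positive units congruent to $1$ modulo $\mathfrak f$. One chooses the
form $a$ and a point $z\in\Q\ga$ so that $z\equiv1\bmod L$ and $\mathfrak a^{-1}L=L+\Z\ga/N$. The number
conjectured in \cite{bcg} to be a unit in the ray class field is
$$u_{\mathfrak a,\mathfrak b}=\Ga_{\mathfrak a^{-1}L}(z)/\Ga_L(z)^N.$$
Since $\ep-1\in\mathfrak f\subseteq L$, Corollary \ref{sm} applies.

\begin{corollary}\label{bcg}
All the numbers $u_{\mathfrak a,\mathfrak b}$ are algebraic.
\end{corollary}

Let $\zeta_{\mathfrak f}(\mathfrak b,s)$ be the partial zeta function of the narrow ray class of
$\mathfrak b$. The limit formula proved in \cite{bcg} states that
\begin{equation}\label{kl}
\log|u_{\mathfrak a,\mathfrak b}|^2
=\pm\big(\zeta_{\mathfrak f}'(\mathfrak{ab},0)-N\zeta_{\mathfrak f}'(\mathfrak b,0)\big),
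\end{equation}
where the sign depends on the choice of orientation and is immaterial here. According to Stark's
conjecture, $\exp\zeta'_{\mathfrak f}(\mathfrak b,0)$ should be a rational power of the absolute value of a
unit. We can now show that it is algebraic.

\begin{corollary}\label{stark}
For any complex cubic field $K$, any $\mathfrak f$ as above and any $\mathfrak b$, the number
$\exp\zeta'_{\mathfrak f}(\mathfrak b,0)$ is algebraic. If $\theta$ is a character of the narrow ray class
group modulo $\mathfrak f$, then $L'(0,\theta)$ is either zero or transcendental.
\end{corollary}

\begin{proof}
The real logarithms of positive algebraic numbers form a vector space $V$ over $\Q$. Fix $\mathfrak a$. By
Corollary \ref{bcg} and \eqref{kl}, we have
$\zeta_{\mathfrak f}'(\mathfrak{ab},0)\equiv N\zeta_{\mathfrak f}'(\mathfrak b,0)\bmod V$ for every class
$\mathfrak b$. If $\mathfrak a$ has order $m$ in the ray class group, iterating this relation gives
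$(N^m-1)\zeta_{\mathfrak f}'(\mathfrak b,0)\in V$. This proves the first statement. It follows that
$L'(0,\theta)=\sum_{\mathfrak b}\theta(\mathfrak b)\zeta'_{\mathfrak f}(\mathfrak b,0)$ is a linear form in
logarithms of algebraic numbers, with algebraic coefficients. By Baker's theorem \cite[Chapter 2]{ba}, such
a form is zero or transcendental.
\end{proof}

The restriction to totally complex ray class fields loses nothing. In the remaining cases with
$\mathfrak f\neq\mathcal O_K$, all the partial zeta functions vanish to at least second order at $s=0$
\cite{ta}.

\end{document}
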